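\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\sumst}{\sideset{}{^*}\sum}
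\newcommand{\sumpl}{\sideset{}{^+}\sum}

\begin{document}

\title{The Cogdell--Piatetski-Shapiro Conjecture for $\GL_4$ near the Cuspidal Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Converse Problem asks which twisted $L$-functions of an admissible representation~$\Pi$ of~$\GL_n(\BA)$ must be controlled in order to conclude that~$\Pi$ is automorphic. Cogdell and Piatetski-Shapiro conjectured that twists by characters suffice, if automorphy is required only at the unramified places. The first case in which this goes below Jacquet's bound~$\left[\frac n2\right]$ is~$n=4$. We prove the conjecture for~$\GL_4$ over~$\BQ$ in a neighbourhood of the cuspidal spectrum: if the character twists of~$\Pi$ are nice, and the Satake parameters of~$\Pi$ approximate those of a cuspidal representation in mean square with any power saving, then the two agree at every unramified prime. We also obtain a strong multiplicity one theorem for tempered Euler products of degree four, not assumed to be automorphic, which allows~$O(x^{1-\eta})$ exceptional primes up to~$x$.
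\end{abstract}

\section{Introduction}

Let~$\Pi=\otimes_v\Pi_v$ be an irreducible admissible representation of~$\GL_n(\BA)$, where~$\BA$ is the ring of adeles of~$\BQ$. We always suppose that the central character~$\omega_\Pi$ is unitary and trivial on~$\BQ^\times$, and that the Euler products of~$\Pi$ and of its contragredient~$\widetilde\Pi$ converge in a half-plane; we then simply call~$\Pi$ \emph{admissible}. For a cuspidal representation~$\tau$ of~$\GL_r(\BA)$, the complete $L$-function~$L(s,\Pi\times\tau)$ is \emph{nice} if it and~$L(s,\widetilde\Pi\times\widetilde\tau)$ are entire and bounded in vertical strips, and
\[
L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)L(1-s,\widetilde\Pi\times\widetilde\tau).
\]

The \emph{Converse Problem} is to decide how large~$r$ has to be for niceness to force automorphy. Characters suffice for~$n=2$, by Jacquet and Langlands (\cite{JL70}), and for~$n=3$, by Jacquet, Piatetski-Shapiro and Shalika (\cite{JPSS79}). Cogdell and Piatetski-Shapiro (\cite{CPS94,CPS99}) showed that~$r\le n-2$ suffices for all~$n\ge3$. The bound predicted by Jacquet is~$r\le\left[\frac n2\right]$. Its local form was studied by Jiang, Nien and Stevens (\cite{JNS15}), and proved by Chai (\cite{Ch19}) and by Jacquet and Liu (\cite{JLi18}).

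For~$n=4$ the twists by~$\GL_2$ cannot simply be dropped. Piatetski-Shapiro showed that a ramified component of a cuspidal representation may be changed without changing any of its character twists (see~\cite{Co14}). The following conjecture says that nothing worse can happen.

\begin{conj}[\cite{CPS99}]\label{conj}
Let~$\Pi$ be admissible, and suppose that~$L(s,\Pi\times\chi)$ is nice for every idele class character~$\chi$. Then there is an automorphic representation~$\pi$ of~$\GL_n(\BA)$, with the same character twisted $L$- and $\epsilon$-factors as~$\Pi$, such that~$\Pi_p\simeq\pi_p$ whenever both are unramified.
\end{conj}

We consider the case~$n=4$. We do not prove the conjecture in full; we prove it for all~$\Pi$ which are near a cuspidal representation, in a weak sense made precise below. Only a few analytic properties of that cuspidal representation are used.

\begin{defn}\label{def:ref}
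An admissible representation~$\pi$ of~$\GL_4(\BA)$, with Dirichlet coefficients~$\lambda_\pi(m)$, is a \emph{reference representation} if:
\begin{itemize}
\item[(a)] every~$\pi_v$ is unitary and generic, and there is~$0\le\theta<\frac12$ such that the Satake parameters at each unramified prime~$p$ have absolute value at most~$p^\theta$;
\item[(b)] $L(s,\pi\times\chi)$ is nice for every primitive Dirichlet character~$\chi$;
\item[(c)] $\sum_{m\le x}|\lambda_\pi(m)|^2\ll x^{1+\eps}$ for every~$\eps>0$, and~$\sum_p|\lambda_\pi(p)|^2/p=\infty$.
\end{itemize}
\end{defn}

\begin{defn}\label{def:close}
Let~$\Pi,\pi$ be admissible representations of~$\GL_4(\BA)$, unramified at all primes outside a finite set~$S$. Expand the quotients of partial $L$-functions as
\[
\frac{L^S(s,\Pi)}{L^S(s,\pi)}=\sum_{d\ge1}\frac{e(d)}{d^s},\qquad
\frac{L^S(s,\widetilde\Pi)}{L^S(s,\widetilde\pi)}=\sum_{d\ge1}\frac{\tilde e(d)}{d^s}.
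\]
We call~$(\Pi,\pi)$ a \emph{close pair} if, for some such~$S$ and some~$\eta>0$,
\[
\sum_{d\ge1}\bigl(|e(d)|^2+|\tilde e(d)|^2\bigr)d^{-1+\eta}<\infty .
\]
\end{defn}

For any two tempered representations this series converges when~$\eta<0$. Thus closeness asks only for an arbitrarily small power saving over the trivial bound.

\begin{thm}\label{thm}
Let~$(\Pi,\pi)$ be a close pair, with~$\pi$ a reference representation. Assume that, for some~$\delta>0$ and all~$Q\ge1$, the function~$L(s,\Pi\times\chi)$ is nice for all but~$O(Q^{2-\delta})$ of the primitive Dirichlet characters~$\chi$ of conductor at most~$Q$. Then
\[
\gamma(s,\Pi_v\times\chi_v,\psi_v)=\gamma(s,\pi_v\times\chi_v,\psi_v)
\]
for every place~$v$ and every character~$\chi_v$ of~$\BQ_v^\times$, and~$\Pi_p\simeq\pi_p$ whenever both are unramified.
\end{thm}

By Piatetski-Shapiro's example, the conclusion cannot be improved to~$\Pi\simeq\pi$. Closeness is easy to recognize. For a prime~$p$ at which both representations are unramified, with Satake parameters~$\alpha_i$ and~$\beta_i$, put
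\[
d_p(\Pi,\pi)=\min\sum_{i=1}^4\bigl(|\alpha_i-\beta_i|+|\alpha_i^{-1}-\beta_i^{-1}|\bigr),
\]
the minimum being over all orderings of the parameters.

\begin{prop}\label{prop:close}
Let~$\Pi$ be admissible and let~$\pi$ be a reference representation. Then~$(\Pi,\pi)$ is a close pair if, for some~$\eta>0$, one of the following holds:
\begin{itemize}
\item[(i)] $\sum_{p\le x}d_p(\Pi,\pi)^2\ll x^{1-\eta}$;
\item[(ii)] $\Pi_p,\pi_p$ are tempered for almost all~$p$, and~$\sum_{p\le x}|\lambda_\Pi(p)-\lambda_\pi(p)|^2\ll x^{1-\eta}$.
\end{itemize}
\end{prop}

Together, Theorem~\ref{thm} and Proposition~\ref{prop:close} give the following. The first part needs no form of the Ramanujan conjecture, and the second involves no automorphic representation.

\begin{cor}\label{cor}
Let~$\Pi$ be an admissible representation of~$\GL_4(\BA)$ whose character twists are all nice, and let~$\eta>0$.
\begin{itemize}
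\item[(i)] If~$\pi$ is a unitary cuspidal representation with~$\sum_{p\le x}d_p(\Pi,\pi)^2\ll x^{1-\eta}$, then~$\Pi_p\simeq\pi_p$ whenever both are unramified. If moreover every~$\Pi_v$ is unitary and generic, then the whole of Conjecture~\ref{conj} holds for~$\Pi$.
\item[(ii)] Let~$\Pi'$ be a second admissible representation of~$\GL_4(\BA)$ with nice character twists. Suppose that both are tempered at every place, that~$\sum_p|\lambda_{\Pi'}(p)|^2/p=\infty$, and that~$\lambda_\Pi(p)=\lambda_{\Pi'}(p)$ for all but~$O(x^{1-\eta})$ primes~$p\le x$. Then~$L(s,\Pi\times\chi)=L(s,\Pi'\times\chi)$ for all~$\chi$.
\end{itemize}
\end{cor}

The closest earlier results are the strong multiplicity one theorems for axiomatically defined $L$-functions, due to Kaczorowski and Perelli (\cite{KP01}), Soundararajan (\cite{S04}), and Farmer, Pitale, Ryan and Schmidt (\cite{FPRS}). They hold in any degree and use no twists, but they stop at the square root: roughly, \cite{S04} allows~$x^{1/2-\eta}$ exceptional primes, and~\cite{FPRS} allows differences of size~$p^{-1/2}$. In those ranges the quotient of the two Euler products is controlled up to the critical line. For a close pair, the quotient is only known to converge slightly to the left of~$\Re(s)=1$.

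Our argument rests on a coincidence peculiar to degree four: there are about~$Q^2$ characters of conductor about~$Q$, and the twisted functional equations exchange sums of lengths~$X$ and~$Q^4/X$. We take~$X$ slightly smaller than~$Q^2$. Comparing the functional equations of~$\Pi$ and~$\pi$ gives an exact identity for each character. By the large sieve, the terms with large~$d$ may be dropped from this identity for most characters. We pair what remains with a product of short Dirichlet polynomials, which has a bounded moment of order greater than two and so does not see the discarded characters. The pairing can be evaluated, and it shows that each local factor of the quotient is constant.

The evaluation uses divisor switching, as in the asymptotic large sieve of Conrey, Iwaniec and Soundararajan (\cite{CIS11}); we prove the version we need in Section~\ref{sec3}. Testing against products of short polynomials is an idea of Rudnick and Soundararajan (\cite{RS05}). The same family of characters has been used in degree four, for non-vanishing and for moments, in~\cite{L05,RY23,CLMR23}. The limits of the method are discussed in Remark~\ref{rmk:end}.

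\section{Basics on twisted $L$-functions}

From now on~$\pi$ is a reference representation,~$\Pi$ is an admissible representation of~$\GL_4(\BA)$, and~$S$ is a finite set of primes outside which both are unramified. We write
\[
L^S(s,\pi)=\sum_m\lambda(m)m^{-s},\qquad L^S(s,\Pi)=\sum_m a(m)m^{-s},
\]
so that~$a=\lambda*e$. The functions~$\lambda,a,e,\tilde e$ are multiplicative and supported on integers prime to~$S$; we extend them by zero to~$\BQ$.

We fix the standard additive character~$\psi$ of~$\BQ\backslash\BA$ and put~$\ee(x)=\exp(2\pi ix)$. A primitive Dirichlet character~$\chi$ modulo~$q$ is identified with the idele class character of finite order such that~$\chi_p(p)=\chi(p)$ for~$p\nmid q$. The symbols~$\sum^*$ and~$\sum^+$ denote sums over primitive characters (or reduced residues) and over even primitive characters. The number~$\eps>0$ is arbitrarily small, and implied constants may depend on it and on all fixed data.

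\subsection{Functional equations}

Put~$L_\pi(s,\chi)=\sum_m\lambda(m)\chi(m)m^{-s}$. For primitive~$\chi$ this is entire and, by the Phragm\'en--Lindel\"of principle, of polynomial growth in vertical strips.

Let~$\chi$ be even and primitive, of conductor~$q$ prime to~$S$. Define
\[
\CA_\Pi(s,\chi)=\prod_{v\in S\cup\{\infty\}}\frac1{L(1-s,\widetilde\Pi_v\times\chi_v^{-1})},\qquad
\CB_\Pi(s,\chi)=\prod_{v\in S\cup\{\infty\}}\frac{\epsilon(s,\Pi_v\times\chi_v,\psi_v)}{L(s,\Pi_v\times\chi_v)} .
\]
Since~$\Pi_p$ is unramified for~$p\mid q$, the product of the $\epsilon$-factors at these primes is~$\omega_\Pi(q)\kappa(s,\chi)$, where
\[
\omega_\Pi(q)=\prod_{p\mid q}\omega_{\Pi_p}(p)^{v_p(q)},\qquad
\kappa(s,\chi)=\prod_{p\mid q}\epsilon(s,\chi_p,\psi_p)^4 .
\]
Note that~$|\kappa(s,\chi)|=q^{2-4\Re(s)}$. If~$L(s,\Pi\times\chi)$ is nice, then
\begin{equation}\label{FE}
\CA_\Pi(s,\chi)L^S(s,\Pi\times\chi)=\omega_\Pi(q)\kappa(s,\chi)\CB_\Pi(s,\chi)L^S(1-s,\widetilde\Pi\times\bar\chi).
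\end{equation}
The same formula holds for~$\pi$. The quotient~$\omega(q)=\omega_\Pi(q)/\omega_\pi(q)$ has the form~$\xi(q)q^{i\nu}$, with~$\nu\in\BR$ and~$\xi$ a Dirichlet character whose modulus is composed of primes in~$S$.

We call a function~$F(s,\chi)$ \emph{elementary} if
\begin{equation}\label{elem}
F(s,\chi)=F_\infty(s)\sum_r f(r)\chi(r)r^{1/2-s},
\end{equation}
where~$F_\infty\ne0$ is entire, of at most exponential growth in each vertical strip, and~$f\neq0$ is a finitely supported function on the subgroup of~$\BQ^\times$ generated by~$S$. As~$\chi_p$ is unramified for~$p\in S$ and~$\chi_\infty=1$, the functions~$\CA_\Pi$ and~$\CB_\Pi$ are elementary. A product of elementary functions is elementary.

\subsection{Mean values}

We recall the large sieve and its hybrid form (\cite[Theorems~7.13 and~7.17]{IK04}). For~$K,T\ge1$,
\begin{align}
\sum_{k\le K}\ \sumst_{\chi\bmod k}\Bigl|\sum_{m\le Z}b_m\chi(m)\Bigr|^2&\le(K^2+Z)\sum|b_m|^2,\label{LS}\\
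\sum_{k\le K}\ \sumst_{\chi\bmod k}\int_{-T}^T\Bigl|\sum_{m\le Z}b_m\chi(m)m^{it}\Bigr|^2dt&\ll(K^2T+Z)\sum|b_m|^2.\label{HLS}
\end{align}
The following consequence is standard.

\begin{lem}\label{lem:second}
For~$K,T\ge1$,
\[
\sum_{k\le K}\ \sumst_{\chi\bmod k}\int_{-T}^T|L_\pi(\tfrac12+it,\chi)|^2dt\ll(KT)^{2+\eps}.
\]
\end{lem}

\begin{proof}
The analytic conductor of~$L(\frac12+it,\pi\times\chi)$ is~$O((KT)^4)$. The approximate functional equation (\cite[Theorem~5.3]{IK04}) therefore expresses its finite part by two smoothed sums of length~$O((KT)^{2+\eps})$. Since~$\pi_p$ is unitary and generic, the Euler factors at~$p\in S$ and their inverses are Dirichlet series converging absolutely on~$\Re(s)=\frac12$, uniformly in~$\chi$, and we estimate them trivially. After Mellin inversion of the smoothing, we are left with Dirichlet polynomials of length~$O((KT)^{2+\eps})$, whose coefficients are~$O(|\lambda(m)|m^{-1/2})$ and independent of~$\chi$ and~$t$. Now apply~\eqref{HLS} and Definition~\ref{def:ref}(c).
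\end{proof}

\begin{lem}\label{lem:local}
Let~$\chi$ be a character modulo~$h$, induced by the primitive character~$\chi^*$, and let~$b\ge1$. Then~$L_b(s,\chi):=\sum_m\lambda(bm)\chi(m)m^{-s}$ is holomorphic on~$\Re(s)\ge\frac12$, where it satisfies
\[
L_b(s,\chi)\ll b^\theta(bh)^\eps|L_\pi(s,\chi^*)|.
\]
\end{lem}

\begin{proof}
The two Euler products differ only at the primes dividing~$bh$. We have~$|\lambda(p^i)|\le(i+1)^3p^{i\theta}$ with~$\theta<\frac12$. So, if~$p\mid bh$ and~$p^i\,\|\,b$, the quotient of the factors at~$p$ is holomorphic and~$O((i+1)^3p^{i\theta})$ on~$\Re(s)\ge\frac12$.
\end{proof}

For primitive~$\chi$, define~$\CL(\chi)\ge0$ by
\[
\CL(\chi)^2=\int_\BR|L_\pi(\tfrac12+it,\chi)|^2(1+|t|)^{-4}dt .
\]
Lemma~\ref{lem:second} gives
\begin{equation}\label{Lmean}
\sum_{k\le K}\ \sumst_{\chi\bmod k}\CL(\chi)^2\ll K^{2+\eps}.
\end{equation}

Let~$\CW$ be the space of smooth functions~$W$ on~$(0,\infty)$ such that~$(y\frac d{dy})^iW(y)\ll\min(y,y^{-1})^A$ for all~$i$ and~$A$. For~$W\in\CW$ and~$Y>0$, put
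\[
\CS(\chi;Y,W)=\sum_m\frac{\lambda(m)\chi(m)}{\sqrt m}W\Bigl(\frac mY\Bigr).
\]
In the notation of Lemma~\ref{lem:local}, Mellin inversion and the Cauchy--Schwarz inequality give, uniformly in~$Y$,
\begin{equation}\label{Sbound}
\sum_m\frac{\lambda(bm)\chi(m)}{\sqrt{bm}}W\Bigl(\frac{bm}Y\Bigr)\ll b^{\theta-1/2}(bh)^\eps\CL(\chi^*).
\end{equation}

\subsection{Reduction to the primes outside $S$}

We call a primitive character~$\chi$ \emph{exceptional} if~$L(s,\Pi\times\chi)$ is not nice.

\begin{lem}\label{lem:red}
In order to prove Theorem~\ref{thm}, it is enough to show that~$\Pi_\ell\simeq\pi_\ell$ for every prime~$\ell\notin S$.
\end{lem}

\begin{proof}
Suppose this is so. Then~$\omega_\Pi=\omega_\pi$. Let~$\rho_v(s,\chi_v)$ be the quotient of the two local gamma factors in the theorem. For non-exceptional~$\chi$, the two functional equations give
\[
\prod_{v\in S\cup\{\infty\}}\rho_v(s,\chi_v)=1 .
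\]
By stability (\cite[Proposition~2.7]{JS85}), we have~$\rho_p(s,\chi_p)=1$ when~$\chi_p$ is sufficiently ramified. If~$\Pi_p$ is not generic, we apply that result to the generic representation with the same supercuspidal support, which has the same gamma factors and central character.

There are~$\gg Q^2$ primitive characters of conductor at most~$Q$ having a prescribed parity and prescribed restrictions to~$\BZ_p^\times$ for~$p\in S$. So some of them are non-exceptional. Taking~$\chi$ highly ramified at every~$p\in S$, we get~$\rho_\infty=1$. Taking it highly ramified at all primes of~$S$ but one, we get~$\rho_p=1$ at the remaining prime. This covers all local characters, since an unramified twist is a shift in~$s$.

Finally, let~$\Pi_p$ and~$\pi_p$ be unramified. Since~$\theta<\frac12$, the function~$\gamma(s,\pi_p,\psi_p)$ has exactly four zeros in the variable~$p^{-s}\in\mathbb C^\times$, namely those of~$L(s,\pi_p)^{-1}$. The zeros of~$\gamma(s,\Pi_p,\psi_p)$ are among the four zeros of~$L(s,\Pi_p)^{-1}$. Hence the Satake parameters agree.
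\end{proof}

\section{An asymptotic large sieve}\label{sec3}

Fix an integer~$j\ge2$, let~$P$ be large, and put
\[
Q=P^{(j+1)/2},\qquad U=P^{1/40}.
\]
Let~$I_1,\ldots,I_j$ be disjoint sets of primes in~$(P,2P]$, and let~$\CN$ be the set of products~$p_1\cdots p_j$ with~$p_i\in I_i$. Our test polynomial is
\[
\CT(\chi)=\prod_{i=1}^j\CT_i(\chi)=\sum_{n\in\CN}\frac{\lambda(n)\chi(n)}{\sqrt n},\qquad
\CT_i(\chi)=\sum_{p\in I_i}\frac{\lambda(p)\chi(p)}{\sqrt p}.
\]
Its length is about~$P^j=Q^2/P$.

A \emph{weight} is a function~$\varpi(q)=\xi(q)w(q/Q)$, where~$\xi$ is a fixed Dirichlet character, of modulus~$N$ say, and~$w$ is a fixed smooth complex function supported in~$[1,2]$. For a function~$f$ of~$\chi$ and an integer~$k\ge1$, we write
\[
\langle f\rangle_\varpi=\frac1Q\sum_q\frac{2\varpi(q)}{\varphi(q)}\sumpl_{\chi\bmod q}f(\chi),\qquad
\Delta_\varpi(k)=\bigl\langle|\chi(k)|^2\bigr\rangle_\varpi\ll1 .
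\]

\begin{prop}\label{prop:als}
Let~$W\in\CW$. For integers~$1\le u,u'\le U$ and for~$P^j/U\le Y\le P^jU$,
\begin{multline*}
\Bigl\langle\chi(u)\bar\chi(u')\,\CS(\chi;Y,W)\,\overline{\CT(\chi)}\Bigr\rangle_\varpi\\
=\sum_{\substack{m\ge1,\ n\in\CN\\um=u'n}}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}W\Bigl(\frac mY\Bigr)\Delta_\varpi(u'n)+O(U^{-1}).
\end{multline*}
\end{prop}

\subsection{A preliminary estimate}

Put~$\alpha(m)=\lambda(m)m^{-1/2}W(m/Y)$ and~$\hat\alpha(y)=\sum_m\alpha(m)\ee(my)$. We first show that~$\hat\alpha$ has little mass near rationals of small denominator.

\begin{lem}\label{lem:major}
Let~$H\ge1$ with~$2H^2<Y$, and let~$\varrho(y)$ be the number of integers~$1\le h\le H$ with~$\|hy\|\le H/Y$. Then
\[
\int_0^1|\hat\alpha(y)|^2\varrho(y)^2dy\ll H^2Y^{-1+\eps}.
\]
\end{lem}

\begin{proof}
Suppose that~$h,h'$ are counted by~$\varrho(y)$, and let~$a,a'$ be the integers nearest to~$hy,h'y$. Then~$|ah'-a'h|\le2H^2/Y<1$. So all the fractions which arise are equal to one reduced fraction~$a/r$. Writing~$y=a/r+z$, we get~$\varrho(y)\le H/(r\max(1,Y|z|))$. After a dyadic decomposition, it is enough to prove that, for~$R,T\ge1$ with~$RT\le4H$,
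\begin{equation}\label{arcs}
\sum_{r\le R}\ \sumst_{a\bmod r}\int_{|z|\le T/Y}|\hat\alpha(a/r+z)|^2dz\ll(RT)^2Y^{-1+\eps}.
\end{equation}

Put~$L_\pi(s,a/r)=\sum_m\lambda(m)\ee(am/r)m^{-s}$. Sorting the terms by~$b=(m,r)$, we have
\[
L_\pi(s,a/r)=\sum_{bh=r}\frac{b^{-s}}{\varphi(h)}\sum_{\chi\bmod h}\tau(\bar\chi)\chi(a)L_b(s,\chi).
\]
The square of the absolute value of the Gauss sum~$\tau(\bar\chi)$ is at most the conductor of~$\chi$. Orthogonality in~$a$ and Lemma~\ref{lem:local} therefore give, on~$\Re(s)=\frac12$,
\[
\sumst_{a\bmod r}|L_\pi(s,a/r)|^2\ll r^\eps\sum_{bkl=r}\frac{b^{2\theta}}l\ \sumst_{\chi\bmod k}|L_\pi(s,\chi)|^2 .
\]
We apply Lemma~\ref{lem:second} with~$K=R/bl$. Since~$2\theta<1$, the sums over~$b$ and~$l$ converge, so that for all~$T'\ge1$
\begin{equation}\label{addmean}
\sum_{r\le R}\ \sumst_{a\bmod r}\int_{-T'}^{T'}|L_\pi(\tfrac12+it,a/r)|^2dt\ll(RT')^{2+\eps}.
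\end{equation}

By Mellin inversion,
\[
\hat\alpha(a/r+z)=\frac1{2\pi}\int_\BR L_\pi(\tfrac12+it,a/r)\,Y^{it}\int_0^\infty W(x)\ee(zYx)x^{it}\frac{dx}x\,dt .
\]
For~$|z|\le T/Y$ the inner integral is~$O((T/|t|)^A)$ for every~$A$, by partial integration. In view of~\eqref{addmean}, we may restrict to~$|t|\le T':=TY^\eps$, with an error smaller than any power of~$Y^{-1}$. What remains is
\[
\int_0^\infty W(x)\Phi(x)\ee(zYx)\frac{dx}x,\qquad
\Phi(x)=\frac1{2\pi}\int_{-T'}^{T'}L_\pi(\tfrac12+it,a/r)(xY)^{it}dt .
\]
Apply Plancherel's formula first in~$z$ and then in~$\log x$. As~$|W(x)|^2/x$ is bounded, the integral over~$z\in\BR$ of the squared modulus of this expression is
\[
\frac1Y\int_0^\infty|W(x)\Phi(x)|^2\frac{dx}{x^2}\ll\frac1Y\int_{-T'}^{T'}|L_\pi(\tfrac12+it,a/r)|^2dt .
\]
Now~\eqref{arcs} follows from~\eqref{addmean}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:als}}

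Put~$\beta(n)=\lambda(n)n^{-1/2}$ for~$n\in\CN$, and~$\beta(n)=0$ otherwise. The sequences~$\alpha$ and~$\beta$ have $\ell^2$-norm~$O(Q^\eps)$. For~$(kk',q)=1$ we have
\[
2\sumpl_{\chi\bmod q}\chi(k)\bar\chi(k')=\sum_\pm\sum_{\substack{cd=q\\d\mid k\mp k'}}\mu(c)\varphi(d).
\]
Hence~$Q$ times the average in the proposition equals
\begin{equation}\label{opened}
\sum_\pm\sum_{\substack{c,d\\(cd,uu')=1}}\mu(c)\varpi(cd)\frac{\varphi(d)}{\varphi(cd)}
\sum_{\substack{(mn,c)=1,\ (n,d)=1\\um\equiv\pm u'n\bmod d}}\alpha(m)\overline{\beta(n)} .
\end{equation}
We evaluate this with error~$O(Q/U)$, in four steps.

{\bf Step (1).} We discard the terms with~$c>U^2$. Detect the congruence by the characters modulo~$d$, and write~$d=kl$, where~$k$ is the conductor of the character. By~\eqref{Sbound}, the sum over~$m$ is~$O(Q^\eps\CL(\chi))$. For fixed~$c$ and~$l$, the sum over~$n$ is a Dirichlet polynomial of length~$O(P^j)$ with coefficients independent of~$k$ and~$\chi$. Put~$K=2Q/cl$. By~\eqref{LS} and~\eqref{Lmean}, these terms contribute
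\[
\ll Q^{-1+\eps}\sum_{\substack{c>U^2\\cl\le2Q}}K(K+P^{j/2})\ll Q^{1+\eps}(U^{-2}+P^{-1/2}).
\]

{\bf Step (2).} Now let~$c\le U^2$, so that~$(n,c)=1$ automatically. We remove the condition~$(n,d)=1$. In each term added,~$g=(n,d)$ exceeds~$P$, and~$g\mid m$ because~$(d,u)=1$. Write~$d=gd'$,~$m=gm'$ and~$n=gn'$. The conditions become
\[
(m',c)=1,\qquad (n',d')=1,\qquad um'\equiv\pm u'n'\bmod d',
\]
and we detect the last two by the characters modulo~$d'=kl$. By~\eqref{Sbound}, the sum over~$m'$ is~$O(Q^\eps g^{\theta-1/2}\CL(\chi))$. The sum over~$n'$ is~$\overline{\beta(g)}$ times a Dirichlet polynomial of length~$O(P^j/g)$ and of $\ell^2$-norm~$O(Q^\eps)$. Also~$\varphi(d)/\varphi(cd)\le1/\varphi(c)$ and~$d'\ge Q/cg$. With~$K=2Q/cgl$, the added terms are
\begin{align*}
&\ll Q^\eps\sum_{c\le U^2}\frac1c\sum_g g^{\theta-1}|\lambda(g)|\,\frac{cg}Q\sum_{l\le 2Q/cg}K\bigl(K+(P^j/g)^{1/2}\bigr)\\
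&\ll Q^\eps\sum_{P<g\le2Q}g^{\theta-1}|\lambda(g)|\Bigl(\frac Qg+\frac{P^{j/2}}{\sqrt g}\Bigr)\ll Q^{1+\eps}P^{\theta-1}.
\end{align*}
In the last step we used~$\sum_{g\le x}|\lambda(g)|\ll x^{1+\eps}$.

We have thus replaced~\eqref{opened} by
\begin{equation}\label{reduced}
\sum_\pm\sum_{\substack{c\le U^2\\(c,uu')=1}}\mu(c)\sum_{\substack{m,n\\(m,c)=1}}\alpha(m)\overline{\beta(n)}\sum_{d\mid um\mp u'n}f_c(d),
\end{equation}
where~$f_c(d)=1_{(d,uu')=1}\varpi(cd)\varphi(d)/\varphi(cd)$. This function is the product of~$w(cd/Q)$ and a function bounded by~$1$ and periodic modulo~$R=cNuu'\ll U^4$.

{\bf Step (3).} Consider the terms of~\eqref{reduced} with~$um-u'n=0$. Here~$u\mid u'$, and~$(m,c)=1$ follows from~$(c,u')=1$. Extending the sum to all~$c$ changes~$\sum_c\mu(c)\sum_df_c(d)$ by~$O(Q/U^2)$, and imposing~$(cd,n)=1$ then changes it by~$O(Q/P)$. The result is
\[
\sum_{(q,u'n)=1}\varpi(q)\frac{\varphi^*(q)}{\varphi(q)},
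\]
where~$\varphi^*=\mu*\varphi$ counts primitive characters. The number of even ones is~$\frac12\varphi^*(q)+O(1)$, so this sum is~$Q\Delta_\varpi(u'n)+O(Q^\eps)$. Since~$\sum_{um=u'n}|\alpha(m)\beta(n)|\ll Q^\eps$, these terms give the main term of the proposition, with an acceptable error.

{\bf Step (4).} In the remaining terms we switch to the complementary divisor~$h=|um\mp u'n|/d$. Terms with~$|um\mp u'n|>U^3P^j$ have~$m\gg UY$, and are negligible by the decay of~$W$. So we may restrict to~$h\le H_0:=U^5Q/P$. Put~$f_c(0)=0$ and~$\hat f_c(x)=\sum_{d\in\BZ}f_c(|d|)\ee(dx)$. Write~$1_{(m,c)=1}=\sum_{a\bmod c}z_a\ee(am/c)$, with~$|z_a|\le1$. For given~$c$ and sign, the sum to be estimated is
\[
\sum_{a\bmod c}z_a\int_0^1\hat\alpha(ux+a/c)\,\overline{\hat\beta(\pm u'x)}\sum_{h\le H_0}\hat f_c(hx)\,dx .
\]

We always have~$\hat f_c\ll Q$. By Poisson summation in the classes modulo~$R$, the value~$\hat f_c(hx)$ is negligible unless
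\[
\|Rhx\|\le RcU/Q\ll U^7/Q .
\]
In that case~$y=ux+a/c$ satisfies~$\|Rhy\|\ll U^8/Q$, because~$c\mid R$; and~$Rh\ll U^9Q/P$. Take~$H=U^{10}Q/P$ in Lemma~\ref{lem:major}. Then~$H/Y\ge U^9/Q$ and~$H^2/Y\le U^{21}/P<\frac12$. So, for large~$P$ and up to a negligible error,
\[
\sum_{h\le H_0}|\hat f_c(hx)|\ll Q\varrho(ux+a/c).
\]
The map~$x\mapsto ux+a/c$ preserves the measure on~$\BR/\BZ$. By the Cauchy--Schwarz inequality, Parseval's identity and Lemma~\ref{lem:major}, each integral is~$O(Q^{1+\eps}U^{11}P^{-1/2})$. Summing over~$a$ and~$c$ gives~$O(Q^{1+\eps}U^{15}P^{-1/2})=O(Q^{1+\eps}U^{-5})$. This completes the proof of Proposition~\ref{prop:als}.

\section{Close pairs and the converse theorem}

We now assume the hypotheses of Theorem~\ref{thm}, with~$S$ and~$\eta\le1$ as in Definition~\ref{def:close}. The series
\[
E(s,\chi)=\sum_de(d)\chi(d)d^{-s},\qquad \widetilde E(s,\chi)=\sum_d\tilde e(d)\chi(d)d^{-s}
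\]
converge absolutely for~$\Re(s)\ge1$, by the Cauchy--Schwarz inequality.

\subsection{An exact identity}

Consider the elementary functions
\[
F_1=\CB_\pi\CA_\Pi,\qquad F_2=\CB_\Pi\CA_\pi,
\]
with~$F_{i,\infty}$ and~$f_i$ as in~\eqref{elem}. Put~$G(s)=\exp((s-\frac12)^2)$ and
\[
W_i(y)=\frac1{2\pi i}\int_{\Re(s)=1/2}G(s)F_{i,\infty}(s)y^{1/2-s}ds .
\]
These are non-zero elements of~$\CW$. For~$\chi$ even and primitive, of conductor~$q$ prime to~$S$, we put
\begin{align*}
V_i(Y,\chi)&=\frac1{2\pi i}\int_{\Re(s)=1/2}G(s)F_i(s,\chi)L_\pi(s,\chi)Y^{s-1/2}ds\\
&=\sum_rf_i(r)\chi(r)\CS(\chi;Y/r,W_i).
\end{align*}
The line of integration may be moved freely, and~$V_i(Y,\chi)\ll\CL(\chi)$ uniformly in~$Y$.

\begin{lem}\label{lem:identity}
If~$\chi$ is not exceptional then, for every~$X>0$,
\[
\sum_d\frac{e(d)\chi(d)}{\sqrt d}V_1(X/d,\chi)=\omega(q)\sum_d\frac{\tilde e(d)\bar\chi(d)}{\sqrt d}V_2(Xd,\chi).
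\]
\end{lem}

\begin{proof}
The function~$F_1(s,\chi)L^S(s,\Pi\times\chi)$ is entire, of at most exponential growth in vertical strips. On~$\Re(s)=2$ it equals~$F_1(s,\chi)L_\pi(s,\chi)E(s,\chi)$. On~$\Re(s)=-1$, applying~\eqref{FE} first to~$\Pi$ and then to~$\pi$, we see that it equals
\begin{multline*}
\omega_\Pi(q)\kappa(s,\chi)\CB_\pi(s,\chi)\CB_\Pi(s,\chi)L^S(1-s,\widetilde\pi\times\bar\chi)\widetilde E(1-s,\bar\chi)\\
=\omega(q)F_2(s,\chi)L_\pi(s,\chi)\widetilde E(1-s,\bar\chi).
\end{multline*}
Its integrals against~$G(s)X^{s-1/2}$ over the two lines are equal. Expanding~$E$ and~$\widetilde E$ gives the identity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm}}

Fix a prime~$\ell\notin S$. By Lemma~\ref{lem:red}, it is enough to prove that~$e(\ell^i)=0$ for all~$i\ge1$. We first choose the parameters.

Fix~$j\ge16/\eta$, so that~$P^2\le Q^{\eta/4}$. Since~$\sum_p|\lambda(p)|^2/p$ diverges, there are arbitrarily large~$P$ with
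\[
\sum_{P<p\le P+P/\log P}\frac{|\lambda(p)|^2}p\ge(\log P)^{-3};
\]
we let~$P\to\infty$ through these values. Each term of the sum is~$O(P^{2\theta-1})$. So these primes can be divided into sets~$I_1,\ldots,I_j$, each contributing at least~$(\log P)^{-4}$. With~$\CN$ and~$\CT$ as in Section~\ref{sec3}, we then have
\begin{equation}\label{sigma}
\sigma:=\sum_{n\in\CN}\frac{|\lambda(n)|^2}n\ge(\log P)^{-4j},\qquad \frac n{P^j}\to1\ \text{ uniformly for }n\in\CN .
\end{equation}

Let~$N$ be a multiple of the modulus of~$\xi$, where~$\omega(q)=\xi(q)q^{i\nu}$, whose prime factors are exactly those in~$S\cup\{\ell\}$. Take~$\varpi(q)=1_{(q,N)=1}w(q/Q)$, with~$w\ge0$ non-zero. Then~$\varpi'=\omega\varpi$ is also a weight, up to the constant factor~$Q^{i\nu}$.

Choose~$r_0$ and~$y_0$ with~$f_1(r_0)W_1(y_0)\ne0$. Fix an integer~$k$, of either sign, and put
\[
X=\ell^kr_0P^j/y_0,\qquad \delta'=\min(\delta,\eta/5),\qquad D=P^{\min(1/80,\,\delta'/4)}.
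\]
Define
\[
\CM(\chi)=\sum_{d\le D}\frac{e(d)\chi(d)}{\sqrt d}V_1(X/d,\chi)-\omega(q)\sum_{d\le D}\frac{\tilde e(d)\bar\chi(d)}{\sqrt d}V_2(Xd,\chi)
\]
and
\[
J=\Bigl\langle\CM(\chi)\,\bar\chi(\ell^kr_0)\,\overline{\CT(\chi)}\Bigr\rangle_\varpi .
\]
Below,~$\chi$ runs through the even primitive characters of conductor~$q\in[Q,2Q]$ prime to~$N$. In Steps~(1) and~(2) we show that~$J$ is small; in Step~(3) we compute it.

{\bf Step (1).} We claim that
\begin{equation}\label{good}
\CM(\chi)\ll D^{-\eta/4}\CL(\chi)+P^{-1}
\end{equation}
for all but~$O(Q^{2-\delta'})$ characters.

Let~$\chi$ be non-exceptional. By Lemma~\ref{lem:identity},~$-\CM(\chi)$ is the same expression taken over~$d>D$. We divide this range into intervals~$(Z,2Z]$, with~$Z=D,2D,4D,\ldots$, and write~$E_Z,\widetilde E_Z$ for the corresponding parts of~$E,\widetilde E$. Up to factors of bounded modulus, each interval contributes the two integrals
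\[
\int GF_1L_\pi(s,\chi)E_Z(s,\chi)X^{s-1/2}ds,\qquad
\int GF_2L_\pi(s,\chi)\widetilde E_Z(1-s,\bar\chi)X^{s-1/2}ds .
\]
Move the first to~$\Re(s)=\frac12+A$, and the second to~$\Re(s)=\frac12-A$, using~\eqref{FE} for~$\pi$. For any~$A\ge1$ they are
\[
O\bigl(Z^{1/2}(X/Z)^A\bigr)\quad\text{and}\quad O\bigl(Z^{1/2}(Q^4/XZ)^A\bigr).
\]
As~$X\asymp Q^2/P$, the intervals with~$Z>Q^2P^2$ contribute~$O(P^{-1})$ in all. For the others we integrate on~$\Re(s)=\frac12$. Both integrals are then~$O(\CL(\chi)\CE_Z(\chi))$, where
\[
\CE_Z(\chi)^2=\int_\BR\bigl(|E_Z(\tfrac12+it,\chi)|^2+|\widetilde E_Z(\tfrac12-it,\bar\chi)|^2\bigr)\exp(-t^2)\,dt .
\]

Given~$D\le Z\le Q^2P^2$, let~$b\ge1$ be the least integer with~$Z^b\ge Q$. Then~$b$ is bounded and~$Z^b\le Q^2P^2$. Since the pair is close,
\[
\sum_{Z<d\le2Z}\frac{|e(d)|^2+|\tilde e(d)|^2}d\ll Z^{-\eta}.
\]
We apply~\eqref{LS} to~$E_Z^b$ and~$\widetilde E_Z^b$. With H\"older's inequality in~$t$ and the divisor bound, this gives
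\[
\sum_\chi\CE_Z(\chi)^{2b}\ll Q^{2+\eps}P^2Z^{-b\eta}.
\]
So the number of~$\chi$ with~$\CE_Z(\chi)>Z^{-\eta/4}$ is
\[
\ll Q^{2+\eps}P^2Z^{-b\eta/2}\le Q^{2-\eta/4+\eps}.
\]
There are~$O(\log Q)$ values of~$Z$ and~$O(Q^{2-\delta})$ exceptional characters, which proves the claim.

{\bf Step (2).} Write~$\|f\|_\rho^\rho=Q^{-2}\sum_\chi|f(\chi)|^\rho$. Each character has weight~$O(Q^{-2+\eps})$ in~$\langle\cdot\rangle_\varpi$, and~$\|\CL\|_2\ll Q^\eps$ by~\eqref{Lmean}. The polynomial~$\CT_i^{j+1}$ has length~$(2P)^{j+1}\ll Q^2$, so~\eqref{LS} gives~$\|\CT_i\|_{2j+2}\ll Q^\eps$. By H\"older's inequality,
\[
\|\CT\|_2\ll\|\CT\|_{2+2/j}\le\prod_{i=1}^j\|\CT_i\|_{2j+2}\ll Q^\eps .
\]
Hence the characters satisfying~\eqref{good} contribute~$O(Q^\eps D^{-\eta/4})$ to~$J$.

For the other characters we use
\begin{equation}\label{triv}
\sum_{d\le D}\frac{|e(d)|+|\tilde e(d)|}{\sqrt d}\ll D^{1/2},
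\end{equation}
which gives~$\CM(\chi)\ll D^{1/2}\CL(\chi)$. By H\"older's inequality with exponents~$2$,~$2+2/j$ and~$2j+2$, they contribute
\[
\ll Q^\eps D^{1/2}Q^{-\delta'/(2j+2)}=Q^\eps D^{1/2}P^{-\delta'/4}\le Q^\eps P^{-\delta'/8}.
\]
Thus~$J$ is bounded by a negative power of~$P$. In particular~$J=o(\sigma)$, by~\eqref{sigma}.

{\bf Step (3).} We expand~$V_1$ and~$V_2$ as sums over~$r$, and apply Proposition~\ref{prop:als} for each~$d$ and~$r$, with the weights~$\varpi$ and~$\varpi'$ respectively. Write~$r/(\ell^kr_0)=u_0/u_0'$ in lowest terms; then~$u_0,u_0'$ are bounded and composed of primes dividing~$N$. The parameters~$(u,u',Y)$ are
\[
(du_0,\,u_0',\,X/dr)\quad\text{and}\quad(u_0,\,du_0',\,Xd/r).
\]
They are in the permitted range for large~$P$, since~$D\le U^{1/2}$. By~\eqref{triv}, the total error is~$O(D^{1/2}/U)=o(\sigma)$.

In the first sum, the diagonal is~$drm=\ell^kr_0n$. As~$d,m,\ell,n$ are prime to~$S$, it forces~$r=r_0$ and~$dm=\ell^kn$. Since~$d<P$, it is empty unless~$k\ge0$ and~$d\mid\ell^k$, and then~$\lambda(m)=\lambda(\ell^k/d)\lambda(n)$. Using~$a=\lambda*e$, we find for large~$P$ the main term
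\[
\sigma\ell^{-k/2}a(\ell^k)c_1(P),\qquad
c_1(P)=\frac{f_1(r_0)}\sigma\sum_{n\in\CN}\frac{|\lambda(n)|^2}nW_1\Bigl(\frac{y_0n}{P^j}\Bigr)\Delta_\varpi(n).
\]
Here~$\Delta_\varpi(n)=\Delta_\varpi(1)+O(P^{-1})$. Moreover~$\Delta_\varpi(1)$ tends to a positive limit, because~$\varphi^*/\varphi$ has a positive mean value on the integers prime to~$N$. By~\eqref{sigma} and the choice of~$r_0,y_0$, the number~$c_1(P)$ tends to a limit~$c_1\ne0$, independent of~$k$.

In the second sum, the diagonal is~$r=r_0$ and~$m=d\ell^kn$. The main term is
\[
\sigma\ell^{-k/2}\sum_{d\le D}\frac{\tilde e(d)\lambda(d\ell^k)}d\,h_P(d),
\]
where
\[
h_P(d)=\frac{f_2(r_0)}\sigma\sum_{n\in\CN}\frac{|\lambda(n)|^2}nW_2\Bigl(\frac{y_0n}{P^j}\Bigr)\Delta_{\varpi'}(dn).
\]
The function~$h_P$ is uniformly bounded and independent of~$k$, and~$h_P(\ell d)=h_P(d)$ since~$\ell\mid N$. The series~$\sum_d|\tilde e(d)\lambda(d\ell^k)|/d$ converges, by the Cauchy--Schwarz inequality, closeness and Definition~\ref{def:ref}(c). So we may extend the sum to all~$d$, at the cost of~$o(\sigma)$. Separating the power of~$\ell$ in~$d$, we obtain~$\sigma\ell^{-k/2}b_kc_2(P)$, where
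\[
b_k=\sum_{i\ge0}\frac{\tilde e(\ell^i)\lambda(\ell^{i+k})}{\ell^i},\qquad
c_2(P)=\sum_{\ell\nmid d}\frac{\tilde e(d)\lambda(d)}d\,h_P(d).
\]
The number~$c_2(P)$ is bounded and independent of~$k$. Passing to a subsequence, we may assume that it has a limit~$c_2$.

{\bf Step (4).} Comparing Steps~(2) and~(3), we conclude that
\[
c_1a(\ell^k)=c_2b_k,\qquad\text{for all }k\in\BZ .
\]
Multiply by~$z^k$, where~$|z|=\ell^{-1/2}$, and sum over~$k$. All the series converge absolutely, since~$\theta<\frac12$ and~$e(\ell^i),\tilde e(\ell^i)\ll\ell^{i(1-\eta)/2}$. Both sides contain the factor~$\sum_i\lambda(\ell^i)z^i$, which is the inverse of a polynomial and so does not vanish. Cancelling it, we get
\[
c_1\sum_{i\ge0}e(\ell^i)z^i=c_2\sum_{i\ge0}\tilde e(\ell^i)(\ell z)^{-i}.
\]
The right side has no positive powers of~$z$, and~$c_1\ne0$. Therefore~$e(\ell^i)=0$ for all~$i\ge1$, that is,~$\Pi_\ell\simeq\pi_\ell$. By Lemma~\ref{lem:red}, this completes the proof of Theorem~\ref{thm}.

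\section{Satake parameters and Hecke eigenvalues}

\subsection{Proof of Proposition~\ref{prop:close}}

We treat~$e$; the argument for~$\tilde e$ is the same. By multiplicativity, it is enough to find~$S$ and~$\eta'>0$ such that
\begin{equation}\label{ppsum}
\sum_{p\notin S}\sum_{k\ge1}|e(p^k)|^2p^{-k(1-\eta')}<\infty .
\end{equation}
We have
\[
\sum_{k\ge0}e(p^k)z^k=\prod_{i=1}^4\Bigl(1+\frac{(\alpha_i-\beta_i)z}{1-\alpha_iz}\Bigr).
\]

In case~(i), write~$d_p=d_p(\Pi,\pi)$, so that~$d_p\ll p^{(1-\eta)/2}$. Choose~$\theta'$ with~$\max(\theta,\frac{1-\eta}2)<\theta'<\frac12$. If~$S$ is large enough, all of~$|\alpha_i|^{\pm1}$ and~$|\beta_i|^{\pm1}$ are at most~$p^{\theta'}$ for~$p\notin S$. Then~$e(p^k)\ll k^3d_pp^{(k-1)\theta'}$ for~$k\ge1$. If~$0<\eta'<1-2\theta'$, the sum~\eqref{ppsum} is~$\ll\sum_pd_p^2p^{-1+\eta'}$, which converges because~$\eta'<\eta$.

In case~(ii), take~$S$ to contain the non-tempered primes. Then~$e(p)=\lambda_\Pi(p)-\lambda_\pi(p)$,~$\tilde e(p)=\overline{e(p)}$, and~$e(p^k),\tilde e(p^k)\ll k^3$. So~\eqref{ppsum} holds for any~$\eta'<\min(\eta,\frac12)$.

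\subsection{Proof of Corollary~\ref{cor}}

A unitary cuspidal representation~$\pi$ of~$\GL_4(\BA)$ is a reference representation. Indeed, its local components are unitary and generic, the bound in~(a) is due to Luo, Rudnick and Sarnak (\cite{LRS99}), and~(b) is due to Godement and Jacquet (\cite{GJ72}). The first half of~(c) follows from the convergence of~$L^S(s,\pi\times\widetilde\pi)$ for~$\Re(s)>1$ (\cite{JS81}). The second half follows from its pole at~$s=1$, since the higher prime powers contribute a convergent series to its logarithm there. This last fact is Hypothesis~H, proved for~$\GL_4$ by Kim (\cite{K06}).

The first assertion of~(i) now follows from Proposition~\ref{prop:close}(i) and Theorem~\ref{thm}. Suppose that~$\Pi_v$ is unitary and generic, and that~$\chi_v$ is unitary. Then the poles of~$L(s,\Pi_v\times\chi_v)$ lie in~$\Re(s)<\frac12$, and those of~$L(1-s,\widetilde\Pi_v\times\chi_v^{-1})$ lie in~$\Re(s)>\frac12$. So the gamma factor determines both $L$-factors, and hence also the $\epsilon$-factor. This gives the second assertion.

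In~(ii),~$\Pi'$ is a reference representation with~$\theta=0$, and~$(\Pi,\Pi')$ is a close pair by Proposition~\ref{prop:close}(ii). By Theorem~\ref{thm} the local gamma factors agree, and these determine the local $L$-factors as before.

\begin{rmk}\label{rmk:end}
Our method compares~$\Pi$ with a given representation. It does not construct an automorphic form, and so it says nothing about a representation~$\Pi$ which is far from every cuspidal one.

The power saving is needed because Proposition~\ref{prop:als} applies only to sums shorter than~$Q^2$ by a power of~$Q$. The dual sums are then longer than~$Q^2$ by the same power, and Step~(1) of the proof of Theorem~\ref{thm} must absorb the resulting loss in the large sieve. For~$n\ge5$ this loss is a fixed power of~$Q$, and an arbitrarily small~$\eta$ cannot absorb it.

For~$n=2m$, the same balance between the size of the family and the length of the sums is expected for twists of rank~$m-1$, one below Jacquet's bound. An analogue of Theorem~\ref{thm} there would need a substitute for~\eqref{LS} on~$\GL_{m-1}$. The work of Iwaniec and Li (\cite{IL07}) shows that such orthogonality is delicate already on~$\GL_2$, and we have not proved this analogue.
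\end{rmk}

\end{document}
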